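\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Spf}{\operatorname{Spf}}

\title{Just-likely intersections on Hilbert modular varieties}
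\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the just-likely intersection conjecture for Hilbert modular varieties of every dimension at a totally split prime $p$: in the product of two generically ordinary subvarieties of complementary dimension, the isogenous pairs are Zariski dense.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime and $k=\overline{\F}_p$. Let $S$ be the fiber over $k$ of a Shimura variety of Hodge type with good reduction at $p$. Every point of $S$ carries an abelian variety, and two points are called isogenous if their abelian varieties are. Two subvarieties of $S$ of complementary dimension need not meet, but one of them can be moved by infinitely many Hecke correspondences. The following prediction came out of an AIM workshop and is stated by Asvin, He and Shankar in \cite[Conjecture 1]{AHS}.

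\begin{conjecture}\label{conj}
Let $X,Y\subset S$ be generically ordinary subvarieties of complementary dimension. Then the isogenous pairs $(x,y)$ are Zariski dense in $X\times Y$. In particular the points of $X$ isogenous to a point of $Y$ are Zariski dense in $X$.
\end{conjecture}

When $X$ is a point, this is a form of the ordinary Hecke orbit conjecture, proved by Chai \cite{C95} for Siegel and Hilbert modular varieties and by van Hoften \cite{vH} for Hodge type. Chai and Oort \cite[Proposition 7.3]{CO} studied curves in a product of two modular curves, and Asvin \cite{As} studied products of any number of modular curves. Maulik, Shankar and Tang \cite{MST} intersected a curve with the special divisors of an orthogonal Shimura variety; see also the recent work \cite{JSY}. The result closest to this paper is \cite{AHS}. It proves the conjecture on a Hilbert modular \emph{surface} at a split prime, for two proper curves of which one is ample. For the analogue in characteristic zero see Tayou and Tholozan \cite{TT}.

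The method of \cite{CO} and \cite{AHS} is to move one curve by a partial Frobenius. The global intersection number then grows, while the multiplicity at any given point stays bounded. In higher dimension three things go wrong. The locus to be avoided is no longer finite, and the intersections along it can have excess dimension. No global product structure is available to control them. Finally, the growth depends on intersection numbers of $X$ and $Y$ with products of partial Hodge bundles, and these can vanish. I know of no earlier result on the conjecture for a simple Shimura variety in which $X$ and $Y$ are both arbitrary of dimension at least two.

The purpose of this paper is to settle the conjecture for Hilbert modular varieties of any dimension at a totally split prime. No assumption of properness, ampleness or large monodromy is made.

\begin{theorem}\label{main}
Let $F$ be a totally real field of degree $d\geq 2$ in which $p$ splits completely. Let $S$ be a connected Hilbert modular variety for $F$ over $k$, of level prime to $p$. Let $X,Y\subset S$ be irreducible, generically ordinary, closed subvarieties of positive dimension with
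\[
\dim X+\dim Y\geq d.
\]
Then the pairs $(x,y)\in X(k)\times Y(k)$ whose abelian varieties are related by an $\cO_F$-linear isogeny of $p$-power degree are Zariski dense in $X\times Y$.
\end{theorem}

\begin{corollary}\label{cor}
Let $F$ and $p$ be as above.
\begin{enumerate}
\item Conjecture \ref{conj} holds for the Hilbert modular varieties of $F$ at $p$.
\item Let $F'\subsetneq F$ be a subfield of degree $d'$, and let $X\subset S$ be irreducible and generically ordinary of codimension at most $d'$. Then $X$ has a Zariski dense set of points isogenous to a power of a $d'$-dimensional abelian variety with real multiplication by $F'$.
\end{enumerate}
\end{corollary}

The proof needs $p$ to be totally split. It does not treat other primes, other Shimura varieties, or the variant of the conjecture in which only prime-to-$p$ isogenies are allowed.

There are two main steps. The first shows that the intersection numbers mentioned above are positive whenever the monodromy allows it (Theorem \ref{positive}). The second shows that, given this positivity, the intersections with partial Frobenius translates cannot all lie in a proper closed subset (Theorem \ref{inter}). The idea of using partial Frobenius maps comes from \cite{CO,AHS}. The first step uses Chai's rigidity argument \cite{C08} and Ax's device \cite{Ax} of taking the Zariski closure of a formal leaf. The second uses auxiliary sections of very unequal weights, as in Diophantine approximation \cite{Fa}.

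The paper is arranged as follows. Section \ref{review} recalls the partial Frobenius maps and their congruence relation. Section \ref{mono} describes the monodromy of a subvariety. Sections \ref{pos} and \ref{int} carry out the two steps, and Section \ref{final} deduces the conjecture.

\section{Partial Frobenius and Nekov\'a\v{r}'s congruence relation}\label{review}

This section collects known facts and draws one consequence from them. The references are Rapoport \cite{Ra}, Goren \cite{Go} and Tian--Xiao \cite{TX}. Write $[d]=\{1,\dots,d\}$ and $I^c=[d]\setminus I$. Subvarieties are irreducible and closed unless stated otherwise.

\subsection{The Hilbert modular variety}
Let $\fp_1,\dots,\fp_d$ be the primes of $F$ above $p$. Let $S$ be a connected component over $k$ of the moduli space of $\mathfrak c$-polarized abelian varieties with real multiplication by $\cO_F$ and full level $N\geq3$, with $\mathfrak c$ and $N$ prime to $p$. Other levels follow by passing to a finite cover. The variety $S$ is smooth of dimension $d$.

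Let $\cA$ be the universal abelian scheme and $G_j=\cA[\fp_j^\infty]$. This is a $p$-divisible group of height two and dimension one. Let $\omega_j$ be its cotangent line. The Kodaira--Spencer map gives
\[
\Omega^1_S=\bigoplus_j\omega_j^{\otimes2},\qquad T_S=\bigoplus_jT_j .
\]
Put $T_I=\bigoplus_{j\in I}T_j$ and $\cL_I=\bigotimes_{j\in I}\omega_j^{\otimes 2}\subset\Omega^{|I|}_S$. By the Serre--Tate theorem the completion of $S$ at a closed point $x$ is a product
\[
\widehat S_x=\prod_j\operatorname{Def}(G_{j,x})=\Spf k[[t_1,\dots,t_d]],
\]
and $\partial/\partial t_j$ spans $T_j$. At an ordinary point one can take $t_j=z_j-1$, where the $z_j$ are the Serre--Tate coordinates.

The locus $S_j$ where $G_j$ is supersingular is a smooth divisor with local equation $t_j$. It is the zero locus of a section $h_j$ of $\omega_j^{\otimes(p-1)}$, and $\omega_j$ is torsion on $S_j$. The minimal compactification $S^*$ is a normal projective variety obtained by adding finitely many cusps, and $S_j$ is closed in $S^*$. So I regard $\omega_j$ as the $\Q$-Cartier class $S_j/(p-1)$ on $S^*$. The sum $\omega=\sum\omega_j$ is ample. Since $\omega_j$ is torsion on $S_j$,
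\begin{equation}\label{square}
\omega_j\text{ is nef, and }\omega_j^2\text{ has degree zero on every cycle.}
\end{equation}
Write $\omega_I=\prod_{j\in I}\omega_j$ for the intersection product. For a subvariety $V\subset S$ of dimension $|I|$, let $\omega_I\cdot V$ be the degree of $\omega_I$ on the closure $\overline V\subset S^*$. It lies in $(p-1)^{-|I|}\Z_{\geq0}$. By \eqref{square}, $\omega^d=d!\,\omega_{[d]}$, so $\omega_{[d]}>0$.

\subsection{The partial Frobenius maps}
Choose $e\geq1$ such that every $\fp_j^e$ has a totally positive generator congruent to $1$ modulo $N$, and put $P=p^e$. Divide $\cA$ by the kernel of the $P$-Frobenius of $G_j$, and rescale the polarization by this generator. After replacing $e$ by a multiple, this defines commuting maps $\Phi_j:S\to S$. They are defined over a finite field, and they are finite universal homeomorphisms of degree $P$. One has
\[
\Phi_j^*G_j=G_j^{(P)},\qquad \Phi_j^*G_i=G_i\quad(i\neq j).
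\]
On completions $\Phi_j$ respects the product structure, and in suitable coordinates it is $t_j\mapsto t_j^P$, $t_i\mapsto t_i$. In particular $d\Phi_j$ kills $T_j$ and is an isomorphism on the other $T_i$.

The complement of $\bigcup S_j$ in $S^*$ is normal and affine, and the cusps have codimension at least two. Hence $\Phi_j$ extends to $S^*$, with $\Phi_j^*\omega_j=P\omega_j$ and $\Phi_j^*\omega_i=\omega_i$ for $i\neq j$.

Put $\Phi^c=\prod\Phi_j^{c_j}$ for $c\in\N^d$, and $\Phi_I=\prod_{j\in I}\Phi_j$. The varieties $\Phi^c(V)$ are called the \emph{translates} of $V$. By the projection formula, $\omega_I\cdot V$ is positive if and only if $\omega_I\cdot\Phi^c(V)$ is.

\subsection{The congruence relation and the class of a subvariety}
Fix $\ell\neq p$. Fix a smooth projective toroidal compactification $\overline S\to S^*$ whose boundary components are smooth toric varieties. Let $W^m$ be the image of $H^m(\overline S,\Q_\ell)$ in $H^m(S,\Q_\ell)$. It is the part of lowest weight, so it is stable under $\Phi_j^*$ and under $\Phi_{j*}=P(\Phi_j^*)^{-1}$.

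\begin{proposition}\label{coh}
Let $2n\leq d$, and let $W_0\subset W^{2n}$ be the span of the $\omega_I$ with $|I|=n$. The eigenvalues of $\Phi_{j*}$ on $W^{2n}/W_0$ are algebraic numbers different from $P$.
\end{proposition}

\begin{proof}
By the known cohomology of Hilbert modular varieties \cite[Chapter III]{Fr}, the quotient is zero if $2n<d$, and is the cuspidal cohomology if $2n=d$. The variety $S$ is a component of a Shimura variety for $\mathrm{GL}_2/F$ of level prime to $p$. There $\Phi_j$ is, up to a diamond operator, the $e$-th power of the partial Frobenius $\varphi_j$. By the congruence relation (\cite[Appendix]{Ne}; see \cite{Wu} for the non-compact case), an eigenvalue of $\varphi_j^*$ on cuspidal cohomology is a root of
\[
x^2-ax+p\zeta .
\]
Here $a$ is the Hecke eigenvalue at $\fp_j$ of a cusp form of parallel weight two, and $\zeta$ is a root of unity. The local component at $\fp_j$ is unitary and generic, so the roots have absolute value strictly between $1$ and $p$. Hence $1$ is not an eigenvalue of $\Phi_j^*$.
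\end{proof}

\begin{lemma}\label{eta}
Let $Y\subset S$ have codimension $n\leq d/2$. Let $A\subset[d]$ have $n$ elements, with $\omega_{A^c}\cdot Y>0$, and let $j\notin A$. There are an integer $m$ and a class
\[
\eta=\sum_{|I|=n}a_I\omega_I,\qquad a_I\in\Q,\quad a_A\neq0,
\]
which is numerically equivalent on $\overline S$ to a $\Q$-cycle supported on the union of the boundary and $Y\cup\Phi_j(Y)\cup\dots\cup\Phi_j^m(Y)$.
\end{lemma}

\begin{proof}
By Proposition \ref{coh} there is $R\in\Q[x]$ with $R(P)\neq0$ and $R(\Phi_{j*})W^{2n}\subset W_0$. Let $Z$ be the closure in $\overline S$ of the cycle $R(\Phi_{j*})[Y]$.

By weights, the kernel of $H^{2n}(\overline S)\to H^{2n}(S)$ is the sum of the Gysin images of the boundary components. These are toric, so the kernel is spanned by boundary cycles. Thus $Z$ is homologically equivalent to a $\Q_\ell$-combination of the $\omega_I$ and boundary cycles. By linear algebra it is numerically equivalent to a $\Q$-combination of them. Let $\eta$ be the part made of the $\omega_I$.

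Now intersect with $\omega_{A^c}$. This class kills boundary cycles, it kills $\omega_I$ for $I\neq A$, and $\Phi_j^*\omega_{A^c}=P\omega_{A^c}$. Therefore $a_A\,\omega_{[d]}=R(P)\,\omega_{A^c}\cdot Y\neq0$.
\end{proof}

\section{Subvarieties and their monodromy}\label{mono}

In this section $V\subset S$ is a subvariety of positive dimension. I attach to it a partition of $[d]$, and record what this partition says about the groups $G_j$.

Fix embeddings of $\overline\Q$ into $\overline\Q_p$ and $\overline\Q_\ell$, so that $\fp_j$ corresponds to an embedding $\sigma_j:F\to\overline\Q$. The $\overline\Q_\ell$-Tate module of $\cA|_V$ is a sum of two-dimensional pieces $H_j$, one for each $\sigma_j$. Let $\mathcal G$ be the identity component of its geometric monodromy group.

\begin{proposition}\label{blocks}
There is a subfield $F_V\subset F$ with the following properties.
\begin{enumerate}
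\item $\mathcal G$ is a product of copies of $\mathrm{SL}_2$ indexed by the embeddings of $F_V$. It acts on $H_j$ through the standard representation of the factor $\sigma_j|_{F_V}$.
\item If $\sigma_i=\sigma_j$ on $F_V$, then $G_i$ and $G_j$ are isogenous over a finite separable extension of $k(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cA_V$ be the geometric generic fiber. It has no $\cO_F$-stable abelian subvariety other than $0$ and itself. Indeed, the rational Tate module of such a subvariety is free over $F\otimes\Q_\ell$ and carries a nondegenerate alternating form, so its rank is even.

Next, $\cA_V$ is not isogenous to an abelian variety defined over $k$. Otherwise there is an $\cO_F$-linear isogeny from a constant one onto $\cA_V$. Over an algebraically closed field, a finite subgroup of a one-dimensional $p$-divisible group is the product of a Frobenius kernel and an \'etale group. So the kernel of the isogeny is defined over $k$. Then $\cA_V$ with all its structures is constant, and $V$ is a point.

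By the Lang--N\'eron theorem, $\mathcal G$ therefore has no invariant vector. It is semisimple \cite{De}, so it maps onto each $\mathrm{SL}(H_j)$. By Goursat's lemma it is a product of copies of $\mathrm{SL}_2$, one for each isomorphism class among the $H_j$.

The connected arithmetic monodromy group normalizes $\mathcal G$ and has the same determinant on every $H_j$. So it is generated by $\mathcal G$ and scalars. Let $E=\operatorname{End}(\cA_V)\otimes\Q$. By the theorem of Zarhin and Mori \cite[Chapter XII]{MB}, $E\otimes\overline\Q_\ell$ is the commutant of $\mathcal G$. This is a product of matrix algebras, and $F\otimes\overline\Q_\ell$ is its diagonal subalgebra. So the center $F_V$ of $E$ is a subfield of $F$, and (1) follows.

Since $p$ splits completely in the maximal subfield $F$ of $E$, the algebra $E\otimes\Q_p$ is a product of matrix algebras over $\Q_p$. Its matrix units give the isogenies in (2).
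\end{proof}

\begin{definition}
The \emph{blocks} of $V$ are the fibers of the map $j\mapsto\sigma_j|_{F_V}$. There are $[F_V:\Q]$ of them, each with $[F:F_V]$ elements. A subvariety and its translates have the same blocks.
\end{definition}

Where $G_j$ is ordinary, its \'etale quotient defines a character $\chi_j$ of the fundamental group with values in $\Z_p^\times$.

\begin{lemma}\label{chi}
If $G_j$ is generically ordinary on $V$, then $\chi_j$ has infinite image on the absolute Galois group of $k(V)$. If $G_i$ and $G_j$ are generically ordinary and $i,j$ lie in different blocks, the same holds for $\chi_i/\chi_j$.
\end{lemma}

\begin{proof}
Suppose that $\chi_i/\chi_j$ has finite image. Pass to a finite \'etale cover of a smooth open subset of $V$, defined over a large finite field. Then there is a constant $c$ with
\[
\chi_i(\mathrm{Fr}_x)=c^{\deg x}\chi_j(\mathrm{Fr}_x)
\]
at all closed points $x$. The value $\chi_j(\mathrm{Fr}_x)$ is a Weil number, and it is an eigenvalue of $\mathrm{Fr}_x$ on $H_j$. So $c$ is algebraic and an $\ell$-adic unit, and each Frobenius has a common eigenvalue on $H_i$ and $H_j\otimes c^{\deg}$.

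This is a closed condition. By Chebotarev's theorem it holds on the whole monodromy group. Thus every element of $\mathcal G$ has a common eigenvalue on $H_i$ and $H_j$, contrary to Proposition \ref{blocks}. In the same way, if $\chi_j$ had finite image, every element of $\mathcal G$ would have the eigenvalue $1$ on $H_j$.
\end{proof}

\begin{lemma}\label{curve}
Every complete curve in $S^*$ meets every $S_j$.
\end{lemma}

\begin{proof}
Suppose that $C$ misses $S_j$. At points over the cusps, $\cA$ has potentially toric reduction, so $\chi_j$ has finite local monodromy there. On a smooth complete cover of $C$, defined over a finite field, $\chi_j$ is then unramified everywhere. By class field theory its geometric image is finite. This contradicts Lemma \ref{chi}.
\end{proof}

\begin{lemma}\label{dimbound}
If $V$ is generically ordinary, then $\dim V\leq[F_V:\Q]$.
\end{lemma}

\begin{proof}
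Let $x$ be a general closed point of $V$. If $i,j$ lie in one block, the isogeny of Proposition \ref{blocks} gives a relation $z_i^a=z_j^b$ on $\widehat V_x$, with $a,b\in\Z_p$ nonzero \cite{Ka}. So $\widehat V_x$ is finite over the formal torus given by one coordinate from each block.
\end{proof}

\section{Positivity of the partial Hodge degrees}\label{pos}

The goal of this section is the following theorem.

\begin{theorem}\label{positive}
Let $V\subset S$ be generically ordinary of dimension $n\geq1$. Let $I\subset[d]$ have $n$ elements, at most one from each block of $V$. Then $\omega_I\cdot V>0$.
\end{theorem}

It follows at once from Propositions \ref{transverse} and \ref{degree} below.

\subsection{Transverse subvarieties}

\begin{definition}
A subvariety $V$ of dimension $|I|$ is \emph{$I$-transverse} if the projection $T_V\to T_I$ is an isomorphism at a general point.
\end{definition}

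This property is preserved by $\Phi_j$ for $j\notin I$. Gaining separability by twisting some of the coordinates is familiar from algebraic matroids \cite{BDP}.

\begin{lemma}\label{insep}
If $\omega_I\cdot V>0$, then $V_m=\Phi_{I^c}^m(V)$ is $I$-transverse for all large $m$.
\end{lemma}

\begin{proof}
One has $\omega_I\cdot V=\deg(V\to V_m)\,\omega_I\cdot V_m$, and the last factor is a positive multiple of $(p-1)^{-|I|}$. So the degrees are bounded, and $V_m\to V_{m+1}$ is birational for large $m$. Its differential is then generically injective. Since $d\Phi_{I^c}$ has kernel $T_{I^c}$, this says that $V_m$ is $I$-transverse.
\end{proof}

\begin{lemma}\label{nonconstant}
Let $x$ be an ordinary closed point of a subvariety $V$ of positive dimension. Then no $t_j$ vanishes identically on $\widehat V_x$.
\end{lemma}

\begin{proof}
Take a curve $C\subset V$ through $x$. By Lemma \ref{curve}, $\omega_j\cdot C>0$. By Lemma \ref{insep}, a translate of $C$ by the $\Phi_i$ with $i\neq j$ is $\{j\}$-transverse. So $dt_j$ is nonzero on every branch of this translate. These $\Phi_i$ do not change $t_j$.
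\end{proof}

\subsection{Independence of the Serre--Tate coordinates}
The next lemma is a case of Chai's rigidity theorem \cite{C08}. I include his argument, because the acting group here is not known to be algebraic.

\begin{lemma}\label{rigid}
Let $\fh\subset\widehat{\mathbb G}_m^I$ be a formally smooth closed formal subscheme over $k$. Suppose $\fh$ is stable under an element $\gamma\in(\Z_p^\times)^I$ all of whose coordinates have infinite order. Then $\fh$ is a subgroup.
\end{lemma}

\begin{proof}
Replace $\gamma$ by a power congruent to $1$ modulo $p^2$, and put $\xi=\log\gamma$. Its coordinates are nonzero, and $\gamma^{p^m}\equiv1+p^m\xi \pmod{p^{2m}}$. Let $\phi(w)$ parametrize $\fh$, and let $f$ vanish on $\fh$. Then
\begin{equation}\label{order}
f\big(\phi(w)\,\phi(w)^{p^m\xi}\big)\ \text{ has order at least }p^{2m}.
\end{equation}
Put $K(w,w')=f(\phi(w)\phi(w')^\xi)$, and suppose $K\neq0$. Let $K_b$ be its part of lowest degree $b$ in $w'$, and let $a$ be the order of $K_b$ in $w$. Choose $m$ with $p^m>\max(a,b)$, such that the $p^m$-th power map fixes the coefficients of $\phi^\xi$ in degree at most $b$.

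The series in \eqref{order} then equals $K_b(w,w^{p^m})$ up to terms of order at least $(b+1)p^m$. The lowest monomials of $K_b$ stay distinct under the substitution $w'=w^{p^m}$, since $a<p^m$. So the order is exactly $a+bp^m$, which is less than $p^{2m}$. This is a contradiction.

Thus $\fh\cdot\fh^\xi\subset\fh$. In particular $\xi$ maps $\fh$ to itself. This map is finite, hence dominant, so $\fh\cdot\fh\subset\fh$. By continuity $\fh$ is stable under all of $\Z_p$, and it is a subgroup.
\end{proof}

\begin{proposition}\label{transverse}
For $V$ and $I$ as in Theorem \ref{positive}, some translate of $V$ is $I$-transverse.
\end{proposition}

\begin{proof}
Let $V_m=\Phi_{I^c}^m(V)$. The generic rank of $T_{V_m}\to T_I$ does not decrease with $m$. Replacing $V$ by some $V_m$, assume that it is a constant $r$. Suppose $r<n$.

\emph{Step 1: the formal image.} Let $x$ be a smooth ordinary point of $V$ where the rank is $r$. Choose $J\subset I$ with $r$ elements such that the $t_j$, $j\in J$, are part of a coordinate system $(t_J,u)$ on $\widehat V_x$. I claim that every $t_i$ with $i\in I$ lies in $k[[t_J]]$.

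If not, take the largest $s$ such that they all lie in $R_s=k[[t_J,u^{p^s}]]$. Then some $dt_J\wedge dt_i$ is a nonzero form on $\Spf R_s$. For $P^m\geq p^s$ the map $\widehat V_x\to V_m$ factors through $\Spf R_s$, and the local ring of $V_m$ injects into $R_s$. So $\cL_{J\cup\{i\}}$ does not restrict to zero at the generic point of $V_m$. The rank on $V_m$ then exceeds $r$, which proves the claim.

So the projection of $\widehat V_x$ to $\widehat{\mathbb G}_m^I$ is a smooth map onto a formally smooth $\fh$ of dimension $r<n$. Its fiber over the origin has dimension $n-r>0$.

\emph{Step 2: moving the base point.} Let $\mathrm{Ig}$ be the Igusa tower over the ordinary locus. It is the $(\Z_p^\times)^d$-torsor of trivializations of the \'etale quotients of the $G_j$. The formal torus $\T=\widehat{\mathbb G}_m^d$ acts on it by adding Kummer extensions to the $G_j$ (see \cite{Ka,Ho}). For a point $y$ of $\mathrm{Ig}$ with values in any ring, the map $g\mapsto gy$ identifies $\T$ with the formal neighborhood of $y$. With a suitable normalization, $\gamma(gy)=g^{\gamma^2}(\gamma y)$ for $\gamma\in(\Z_p^\times)^d$.

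Shrink $V$ to a smooth ordinary affine neighborhood of $x$. Let $\widetilde V$ be its preimage in $\mathrm{Ig}$, and lift $x$ to $\widetilde V$. For a point $y$ of $\widetilde V$ put
\[
V_y=\{g\in\T: gy\in\widetilde V\}.
\]
Then $V_x=\widehat V_x$, $V_{gx}=g^{-1}V_x$ and $V_{\gamma x}=\gamma^2(V_x)$.

Let $\mathfrak z\subset\T$ be a closed formal subscheme. Let $\Lambda\subset V_x$ be a formally smooth one, such that $g^{-1}V_x\subset\mathfrak z$ for all points $g$ of $\Lambda$. Let $L\subset V$ be the Zariski closure of $\Lambda$, and let $\Gamma_L$ be the image of the Galois group of $k(L)$ under $(\chi_1,\dots,\chi_d)$. Then
\begin{equation}\label{move}
\gamma^2(V_x)\subset\mathfrak z\qquad\text{for all }\gamma\in\Gamma_L .
\end{equation}
Indeed, the $V_y$ form a formally smooth family, so the condition $V_y\subset\mathfrak z$ defines a closed subscheme of $\widetilde V$. This subscheme contains $\Lambda x$, hence its Zariski closure. That closure is an irreducible component of the preimage of $L$, and its stabilizer is $\Gamma_L$. So it contains $\gamma x$.

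\emph{Step 3: conclusion.} Apply \eqref{move} with $\mathfrak z$ the preimage of $\fh$ in $\T$, and $\Lambda$ the fiber found in Step 1. Then $\dim L>0$, and $\fh$ is stable under the squares of the elements of $\Gamma_L$. By Lemma \ref{chi}, each coordinate is infinite on $\Gamma_L$. So $\Gamma_L$ has an element all of whose coordinates have infinite order. By Lemma \ref{rigid}, $\fh$ is a proper subgroup of $\widehat{\mathbb G}_m^I$. Hence the module
\[
M=\Big\{a\in\Z_p^I:\ \prod_{j\in I} z_j^{a_j}=1\text{ on }V_x\Big\}
\]
is nonzero.

For $a\in M$, apply \eqref{move} with $\mathfrak z$ the kernel of $a$ and $\Lambda=V_x$. This shows that $M$ is stable under $\Gamma_V$, acting through the characters $\chi_j^2$, $j\in I$. These are pairwise distinct by Lemma \ref{chi}. So $M$ contains a nonzero multiple of a coordinate vector, and some $z_j$ equals $1$ on $V_x$. This contradicts Lemma \ref{nonconstant}.
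\end{proof}

\subsection{From transversality to positivity}
The next argument is modeled on the negativity of an exceptional divisor \cite{Mu}. It takes place along $S_I=\bigcap_{j\in I}S_j$, which is proper.

Let $R=k[[t_j:j\in I]]$ be the deformation ring of a product of supersingular groups indexed by $I$, and let $\fm$ be its maximal ideal. Let $\Gamma$ be the product of their automorphism groups. It acts on each $R/\fm^s$ through a finite quotient. By Lazard's theorem the $G_j$, $j\in I$, become constant on a pro-\'etale $\Gamma$-torsor over $S_I$. Lubin--Tate theory \cite{LT} then gives, for each $s$, a finite \'etale Galois cover of the $s$-th infinitesimal neighborhood of $S_I$, with an equivariant map to $\operatorname{Spec}R/\fm^s$.

Consequently a $\Gamma$-stable $\fm$-primary ideal of $R$ defines an ideal sheaf on $S^*$ with cosupport $S_I$. I denote it by the same letter. The ideal $\fm$ gives the sheaf generated by the $h_j$, $j\in I$.

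\begin{proposition}\label{degree}
If $V$ is $I$-transverse and $n=|I|\geq1$, then $\omega_I\cdot V>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: an arc.} Applying Lemma \ref{curve} $n$ times gives a point $x\in V\cap S_I$. Choose local equations $e_1,\dots,e_{d-n}$ which cut out $V$ generically. By transversality, $\Delta=\det(\partial e_i/\partial t_j)_{j\notin I}$ is nonzero on $V$. Take an arc $t(s)\in k[[s]]^d$ on $V$ through $x$, on which $\Delta\neq0$.

Let $w_j$, $j\in I$, be indeterminates, and let $m$ be large. For $j\in I$, replace $t_j(s)$ by its truncation modulo $s^m$ plus $w_js^m$. By Hensel's lemma the other coordinates can be adjusted so that the equations $e_i=0$ still hold. The result is an arc over $k(w)$ through $x$. It is as close as we like to the first arc, so it lies on $V$.

Let $\nu$ be the order of vanishing along the new arc. The field $k(t_j:j\in I)$ embeds in $k(w,s)$, which has transcendence degree one over it. The residue field of $k(w,s)$ has transcendence degree $n$ over $k$. So the residue field of $k(t_j:j\in I)$ has transcendence degree at least $n-1$. Hence there are $b_1,\dots,b_n\in\fm$ with the same value, such that the residues of $b_2/b_1,\dots,b_n/b_1$ are algebraically independent.

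The ideal $\fb_0=\{f\in R:\nu(f)\geq\nu(b_1)\}$ is $\fm$-primary, so it has finitely many $\Gamma$-conjugates. Let $\fb$ be their product. Multiplying the $b_i$ by a common factor gives elements of $\fb$ of minimal value with the same ratios.

\emph{Step 2: intersection numbers.} Blow up $\overline V$ along $\fm\fb$. Let $E$ and $E_\fb$ be the Cartier divisors defined by $\fm$ and $\fb$. They have the same support $\mathcal E$, which lies over $S_I$.

On a finite \'etale cover $\mathcal E'$ of $\mathcal E$, the generators of $\fb$ generate $\cO(-E_\fb)$, and likewise for $\fm$. So $-E$ and $-E_\fb$ are nef on $\mathcal E$. The arc lifts to the blow-up. Its center shows that the map from $\mathcal E'$ to projective space given by $\fb$ has an image of dimension $n-1$. Therefore
\[
-(-E_\fb)^n=E_\fb\cdot(-E_\fb)^{n-1}>0 .
\]
Choose $a\geq1$ with $\fm^a\subset\fb$. Then $aE-E_\fb$ is effective and supported on $\mathcal E$, so
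\[
(-E_\fb)^n-(-aE)^n=(aE-E_\fb)\cdot\sum_{i=0}^{n-1}(-E_\fb)^i(-aE)^{n-1-i}\geq0 .
\]
Hence $-(-E)^n>0$.

Finally, the $h_j$, $j\in I$, give sections of the $n$ line bundles $(p-1)\omega_j-E$ with no common zero. So the product of these classes is zero. As $\omega_j$ is torsion on $\mathcal E$, this reads $(p-1)^n\,\omega_I\cdot V=-(-E)^n$.
\end{proof}

\section{Intersections in case the degrees are positive}\label{int}

This section proves the following.

\begin{theorem}\label{inter}
Let $X,Y\subset S$ be subvarieties of dimensions $n$ and $d-n$, with $1\leq n\leq d/2$ and $X$ generically ordinary. Suppose there are disjoint subsets $A,B\subset[d]$ with $n$ elements such that
\[
\omega_A\cdot X,\qquad\omega_B\cdot X,\qquad\omega_{A^c}\cdot Y,\qquad\omega_{B^c}\cdot Y
\]
are all positive. Then for any nonempty open sets $U_X\subset X$ and $U_Y\subset Y$ there are $b,c\in\N^d$ with $\Phi^c(U_X)\cap\Phi^b(U_Y)\neq\emptyset$.
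\end{theorem}

Number the primes so that $A=\{1,\dots,n\}$ and $B=\{d-n+1,\dots,d\}$.

\subsection{Ideas of the proof}
I move $X$ by $\Phi^c$, with $c_j$ large for $j\in A$. By Lemma \ref{eta}, its intersection number with a fixed union of translates of $Y$ has the size of $Q=\prod_{j\in A}P^{c_j}$.

Suppose that this intersection avoids the given open sets. The moving variety is tangent to $T_B$ for all $c$, so the Jacobian of the intersection problem does not depend on $c$. Hensel's lemma then bounds the multiplicities by the order of contact with a fixed subscheme of codimension $n+1$. Such a subscheme lies with high multiplicity on a divisor whose weights at $A$ are small. That divisor meets the moving variety in an arbitrarily small multiple of $Q$, which is a contradiction.

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{escape}
Let $\Sigma\subsetneq S^*$ be closed. There is $m\geq1$ with the following property. If $c_d,c_{d-1},\dots,c_1$ are multiples of $m$, each sufficiently large in terms of the earlier ones, then $\Phi^c(X)\not\subset\Sigma$.
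\end{lemma}

\begin{proof}
Take a smooth ordinary point $x\in X(k)$. The $\Phi_j$ are bijective and defined over a finite field, so there is $m$ with $\Phi_j^m(x)=x$ for all $j$. By Lemma \ref{nonconstant} there is an arc on $X$ through $x$ along which each $t_j$ has a finite order $o_j>0$. Along the image of this arc under $\Phi^c$, the order of $t_j$ is $o_jP^{c_j}$.

Let $f\in k[[t_1,\dots,t_d]]$ be a nonzero series vanishing on $\Sigma$. Let $\alpha$ be its lexicographically smallest exponent. Suppose that $o_jP^{c_j}>\sum_{i>j}\alpha_io_iP^{c_i}$ for all $j$. Then $t^\alpha$ has strictly smaller order than every other monomial of $f$. So $f$ does not vanish on the image of the arc.
\end{proof}

For an ideal sheaf and a valuation $v$ with a center, I write $v(\cdot)$ for the least value of a local section of the ideal.

\begin{lemma}\label{aux}
Let $\fb$ be an ideal sheaf on $S^*$ whose cosupport has dimension at most $d-n-1$, and let $\tau\geq1$ be an integer. There are positive integers $M,\rho$ and a nonzero section $\sigma$ of $\rho L$, where
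\[
L=\sum_{j\in A}\omega_j+M\sum_{j\notin A}\omega_j ,
\]
such that $\sigma$ vanishes on $\rho\tau$ times the exceptional divisor of the blow-up of $\fb$.
\end{lemma}

\begin{proof}
Let $E$ be the exceptional divisor. Choose $m$ so that $m\omega$ and $K=m\omega-E$ are globally generated line bundles. For $0\leq i\leq\rho\tau$ one has $\rho L-iE=\rho L+iK-im\omega$. Multiplying by general sections gives
\[
h^0(E,\rho L-iE)\leq h^0(E,\rho L+\rho\tau K).
\]
Since $L$ is ample on $S^*$ and $L+\tau K$ is nef, for large and divisible $\rho$
\[
h^0(\rho L-\rho\tau E)\geq\frac{\rho^d}{d!}\Big(L^d-d\tau\,(L+\tau K)^{d-1}\cdot E\Big)+o(\rho^d).
\]
By \eqref{square}, $L^d=d!\,M^{d-n}\omega_{[d]}$. The image of $E$ in $S^*$ has dimension at most $d-n-1$. So $(L+\tau K)^{d-1}\cdot E$ is a polynomial in $M$ of degree at most $d-n-1$. For large $M$ the bracket is positive. The sections descend to $S^*$ because it is normal.
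\end{proof}

\subsection{Bounding the multiplicities}\label{data}
From now on suppose that the conclusion of Theorem \ref{inter} fails. By Lemma \ref{insep}, replace $Y$ and $U_Y$ by a translate so that $Y$ is $B^c$-transverse.

Apply Lemma \ref{eta} with $j=d$. It gives a class $\eta$ and a union $Y^\sharp=\bigcup_{i\leq m}\Phi_d^i(Y)$. Every component of $Y^\sharp$ is $B^c$-transverse. Let $Y^\circ$ be a dense open subset of $Y^\sharp$ contained in $\bigcup_i\Phi_d^i(U_Y)$. Then
\begin{equation}\label{empty}
\Phi^c(U_X)\cap Y^\circ=\emptyset\qquad\text{for all }c\in\N^d .
\end{equation}
Let $Z\subset S^*$ be the union of $Y^\sharp$ and the cusps, and let $\fa$ be its ideal.

The bundle $\cL_B^{\otimes(p-1)}$ extends to a line bundle on $S^*$. Cover $S^*$ by finitely many affine charts on which it is trivial. On each chart make the following choices.
\begin{itemize}
\item Choose $f_1,\dots,f_n\in\fa$ which generate $\fa$ at the generic points of $Y^\sharp$.
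\item Let $\delta$ be the $(p-1)$-th power of the $\cL_B$-component of $df_1\wedge\dots\wedge df_n$. It is a regular function on the chart, also at the cusps, by normality. By transversality it is nonzero on each component of $Y^\sharp$ meeting the chart.
\item Choose a function $g$ which vanishes on $Z\setminus Y^\circ$, but not identically on any such component.
\end{itemize}
The ideal $\fa+(g\delta)$ has cosupport of dimension at most $d-n-1$. Fix an ideal sheaf $\fb$ on $S^*$, with cosupport of dimension at most $d-n-1$, which is contained in $\fa+(g\delta)$ on every chart. These data depend only on $Y$ and $U_Y$.

\begin{proposition}\label{hensel}
Let $X'$ be a $B$-transverse translate of $X$. There is an effective ample divisor $\fd$ on $\overline{X'}$ with the following property. Let $c\in\N^d$ satisfy $c_j=0$ for $j\in B$ and $c_j\geq1$ for $j\notin B$. Then for every discrete valuation $v$ of $k(X')$ which is trivial on $k$,
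\[
v(\Phi^{c*}\fa)\leq2\,v(\Phi^{c*}\fb)+v(\fd).
\]
\end{proposition}

\begin{proof}
Cover $\overline{X'}$ by finitely many affine charts on which $\cL_B^{\otimes(p-1)}$ has a generator. Embed each chart in an affine space $\mathbb A^{n+m}$. Choose polynomials $e_1,\dots,e_m$ vanishing on the chart, with generically independent differentials. Let $\varrho$ be the rational $n$-form on $X'$ whose product with $de_1\wedge\dots\wedge de_m$ is the standard volume form.

Under $\cL_B\subset\Omega^n_S\to\Omega^n_{X'}$, the chosen generator maps to $\theta\varrho^{\otimes(p-1)}$ for some $\theta\in k(X')$. Since $X'$ is $B$-transverse, $\theta\neq0$. Let $U'\subset X'$ be the image of $U_X$. Choose $\fd$ whose support contains $\overline{X'}\setminus U'$, and whose local equations are divisible by $\theta^2$ on each chart. Nothing so far depends on $c$.

Write $v_c$ for the value of a pull-back by $\Phi^c$. We may assume $v_c(\fa)>0$. Let $\xi$ be the center of $v$ on $\overline{X'}$, and fix charts containing $\xi$ and $\Phi^c(\xi)$. Lift the functions $F_i=f_i\circ\Phi^c$ to the local ring of $\mathbb A^{n+m}$ at $\xi$. Let $J$ be the Jacobian determinant of $(e_1,\dots,e_m,F_1,\dots,F_n)$. On $X'$ one has $dF_1\wedge\dots\wedge dF_n=J\varrho$.

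Pull-back by $\Phi^c$ kills $\cL_I$ for every other set $I$ with $n$ elements. It is an isomorphism on $\cL_B$. By normality it is also an isomorphism on the extension of $\cL_B^{\otimes(p-1)}$ to $S^*$. So, up to a unit at $\xi$,
\[
J^{p-1}=\theta\cdot(\delta\circ\Phi^c).
\]
In particular $2v(J)\leq2v_c(\delta)+v(\fd)$. Put $\mu=\min_iv(F_i)$, so that $\mu\geq v_c(\fa)>0$. There are two cases.

Suppose first that $J$ vanishes at $\xi$. I claim that $\mu\leq2v(J)$. The generic point of $X'$ gives a point $y$ of $\mathbb A^{n+m}$ over the completed valuation ring of $v$. If $\mu>2v(J)$, Hensel's lemma gives a common zero $y^*$ of the $e_i$ and $F_i$, with the same reduction as $y$ and with $J(y^*)\neq0$. A nondegenerate zero of a system defined over $k$ is a $k$-point. So $y^*=\xi$, which contradicts $J(\xi)=0$.

Suppose next that $J$ is a unit at $\xi$. Then $\xi$ is a closed point, and the $F_i$ generate the maximal ideal of $\overline{X'}$ at $\xi$. By \eqref{empty}, either $\xi\notin U'$ or $\Phi^c(\xi)\in Z\setminus Y^\circ$. So $\fd$ or $g\circ\Phi^c$ vanishes at $\xi$, and $\mu\leq v(\fd)+v_c(g)$.

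In both cases $v_c(\fa)\leq2v_c(g\delta)+v(\fd)$. Hence
\[
v_c(\fa)\leq2\min\big(v_c(\fa),v_c(g\delta)\big)+v(\fd)\leq2v_c(\fb)+v(\fd).\qedhere
\]
\end{proof}

\subsection{Comparison of degrees: proof of Theorem \ref{inter}}
\emph{Constants depending only on $Y$ and $U_Y$.} By de Jong's theorem \cite{dJ} there is an alteration $\widetilde S\to\overline S$, with $\widetilde S$ smooth and projective, on which the reduced preimage of $Z$ is a strict normal crossings divisor $D=\sum D_i$. Fix an ample divisor $H$ on $\widetilde S$.

By Lemma \ref{eta}, the pull-back of $\eta$ is numerically equivalent to a sum of cycles $\beta_i$, where $\beta_i$ has codimension $n-1$ in $D_i$. On a projective variety, the degree with respect to an ample class is strictly positive on the nonzero classes of the closed cone of effective cycles \cite[Theorem 1.4]{FL}. So there is $C_0$ such that
\begin{equation}\label{norm}
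|\beta_i\cdot V|\leq C_0\,H^{n-1}\cdot V
\end{equation}
for all $i$ and all subvarieties $V\subset D_i$ of dimension $n-1$.

Since $\omega$ is big on $\widetilde S$, there are $m_0$ and an effective divisor $D'$ linearly equivalent to $m_0\omega-H$. Put $C=C_0m_0^{n-1}$. Let $\Sigma_0\subsetneq S^*$ be a closed set containing $Z$, the cosupport of $\fb$, the image of $D'$, and the locus over which $\widetilde S$ is not finite.

\emph{Choice of the section and of the translates.} Choose an integer $\tau$ with
\begin{equation}\label{tau}
\tau>2C\,n!/|a_A| .
\end{equation}
Let $L$, $\rho$ and $\sigma$ be given by Lemma \ref{aux}, and put $\Sigma=\Sigma_0\cup\{\sigma=0\}$.

Now choose exponents as in Lemma \ref{escape}. First choose those indexed by $B$, and translate $X$ by them. By Lemma \ref{insep}, a further translate $X'$ by a power of $\Phi_{B^c}$ is $B$-transverse. Choose the remaining exponents larger than this power, keeping those outside $A$ fixed and letting those in $A$ grow. This gives a sequence of $c\in\N^d$ such that $\Phi^c(X')\not\subset\Sigma$ and
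\[
c_j=0\ \ (j\in B),\qquad c_j\geq1\text{ is constant}\ \ (j\notin A\cup B),\qquad c_j\to\infty\ \ (j\in A).
\]
Let $\fd$ be the divisor attached to $X'$ by Proposition \ref{hensel}.

\emph{The estimate.} For each $c$, form the fiber product of $\Phi^c:\overline{X'}\to S^*$ with $\widetilde S$. Let $T$ be the normalization of a component which dominates $\overline{X'}$. It is projective and generically finite over $\overline{X'}$. I pull all classes and ideals back to $T$ without changing their names.

For a prime divisor $v$ of $T$, put $d_v=H^{n-1}\cdot v\geq0$. The image of $T$ is not contained in $D$, so \eqref{norm} gives
\[
|\eta\cdot T|\leq C_0\sum_vv(D)\,d_v .
\]
One has $v(D)\leq v(\fa)$, because $D$ is reduced. Proposition \ref{hensel} gives $v(\fa)\leq2v(\fb)+v(\fd)$. Lemma \ref{aux} gives $v(\fb)\leq v(\sigma)/\rho\tau$, and $\sigma$ is nonzero on $T$. Therefore
\[
|\eta\cdot T|\leq C_0\Big(\frac2\tau L+\fd\Big)\cdot H^{n-1}\cdot T\leq C\Big(\frac2\tau L+\fd\Big)\cdot\omega^{n-1}\cdot T .
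\]
In the last step each $H$ is replaced in turn by $m_0\omega$. This is allowed because $D'$ is effective on $T$ and the other factors are nef. Dividing by the degree of $T$ over $\overline{X'}$ gives
\begin{equation}\label{key}
|\Phi^{c*}\eta\cdot X'|\leq C\Big(\frac2\tau\Phi^{c*}L+\fd\Big)\cdot(\Phi^{c*}\omega)^{n-1}\cdot X' .
\end{equation}

Put $Q=\prod_{j\in A}P^{c_j}$ and expand, using \eqref{square} and $\Phi^{c*}\omega_j=P^{c_j}\omega_j$. A monomial which omits some $\omega_j$ with $j\in A$ has coefficient $o(Q)$. The coefficients of $L$ at $A$ are equal to $1$. So
\begin{align*}
\Phi^{c*}\eta\cdot X'&=a_A\,Q\,(\omega_A\cdot X')+o(Q),\\
\Phi^{c*}L\cdot(\Phi^{c*}\omega)^{n-1}\cdot X'&=n!\,Q\,(\omega_A\cdot X')+o(Q),\\
\fd\cdot(\Phi^{c*}\omega)^{n-1}\cdot X'&=o(Q).
\end{align*}
Since $\omega_A\cdot X'>0$, the limit of \eqref{key} is $|a_A|\leq2C\,n!/\tau$. This contradicts \eqref{tau} and proves Theorem \ref{inter}. \qed

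\section{Proof of the conjecture}\label{final}

It remains to find the sets $A$ and $B$, and to pass from products of open sets to arbitrary open subsets of $X\times Y$.

\begin{lemma}\label{AB}
Let $X,Y\subset S$ be generically ordinary of dimensions $n$ and $d-n$, with $1\leq n\leq d/2$. Then there are sets $A,B$ satisfying the hypothesis of Theorem \ref{inter}.
\end{lemma}

\begin{proof}
By Theorem \ref{positive} it is enough to find disjoint $A,B$ with $n$ elements such that $A$ and $B$ meet each block of $X$ at most once, while $A^c$ and $B^c$ meet each block of $Y$ at most once. By Lemma \ref{dimbound}, $X$ has at least $n$ blocks and $Y$ has at least $d-n$.

Suppose $F_Y=F$. Then the condition for $Y$ is empty. If $F_X=F$, any disjoint $A,B$ will do. Otherwise the blocks of $X$ have at least two elements. Take $n$ of these blocks, and from each put one element in $A$ and another in $B$.

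Suppose $F_Y\neq F$. Then $n=d/2$ and the blocks of $Y$ are pairs. The blocks of $X$ are pairs or single elements. Join two indices when they form a block of $X$ or of $Y$. This graph is a union of two matchings, so it is bipartite. Let $A$ and $B=A^c$ be its two color classes. Each contains one element of every block of $Y$, so each has $n$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal I\subset X(k)\times Y(k)$ be the set of pairs in the statement. I first show that $\mathcal I$ meets $U_X\times U_Y$ for all nonempty open sets $U_X\subset X$ and $U_Y\subset Y$.

Replace $X$ and $Y$ by subvarieties of positive complementary dimensions, passing through ordinary points of $U_X$ and $U_Y$. By symmetry assume $\dim X\leq d/2$. Lemma \ref{AB} and Theorem \ref{inter} give $x\in U_X$ and $y\in U_Y$ with $\Phi^c(x)=\Phi^b(y)$. Then $(x,y)\in\mathcal I$.

Now return to the original $X$ and $Y$; for curves, the next step is in \cite{AHS}. Suppose that a nonzero function
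\[
\sum_{i=1}^m a_i(x)\,b_i(y)
\]
on a product of affine open sets vanishes on $\mathcal I$. Take $\F_q$ large enough that $S$, $X$ and its open set are defined over it. We may assume that the $a_i$ are defined over $\F_q$ and linearly independent, and that $b_1\neq0$.

Frobenius is an $\cO_F$-linear isogeny of $p$-power degree. So $\mathcal I$ is stable under the $q$-Frobenius of the first factor. For $(x,y)\in\mathcal I$ in these open sets it follows that
\[
\sum_ia_i(x)^{q^s}b_i(y)=0\qquad\text{for all }s\geq0 .
\]
The Moore determinant $\Delta=\det(a_i^{q^s})_{1\leq i\leq m,\ 0\leq s<m}$ is a nonzero function on $X$. The equations show that $\mathcal I$ misses $\{\Delta\neq0\}\times\{b_1\neq0\}$. This contradicts the first part of the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Any two connected Hilbert modular varieties for $F$ over $k$, of level prime to $p$, are linked by a finite \'etale correspondence given by prime-to-$p$ isogenies. So in (1) one may move $Y$ into the component containing $X$, and treat the irreducible components separately. If both dimensions are positive, apply Theorem \ref{main}. If one of the varieties is a point, the statement is Chai's theorem \cite{C95} that an ordinary Hecke orbit is dense.

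For (2), the prime $p$ splits completely in $F'$. The functor $-\otimes_{\cO_{F'}}\cO_F$ maps a Hilbert modular variety for $F'$ onto a generically ordinary subvariety of dimension $d'$ in one for $F$. Move it into $S$ as above, and apply Theorem \ref{main} with this subvariety as $Y$.
\end{proof}

\end{document}
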